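# Clustering location mixtures with arbitrary noise in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We observe a mixture of $k$ translates of a distribution $D$ on $\mathbb R^d$, and we can sample from $D$. We assume nothing about the moments, symmetry, smoothness or Fourier decay of $D$. Suppose that the nearest-centroid rule with the true centroids still works when the noise is magnified by $O(\log^2k)$. We prove that the centroids can then be learned in time $\mathrm{poly}(d,k)$. If the distances between centroids are comparable, we prove that separation $O(\log k)$ suffices for every noise law of unit scale, even when individual points cannot be labeled. Polynomial time at polylogarithmic separation was previously known only for noise that satisfies a Poincaré inequality or has a slowly decaying Fourier transform.

## 1. Introduction

We observe independent copies of
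$$Y=\theta_Z+W,\qquad \mathbb P(Z=j)=\pi_j .$$
The centroids $\theta_1,\dots,\theta_k\in\mathbb R^d$ are unknown, and the noise $W\sim D$ is independent of $Z$. Write $\Theta=\{\theta_1,\dots,\theta_k\}$, $\nu=\sum_j\pi_j\delta_{\theta_j}$ and $\Delta=\min_{i\ne j}|\theta_i-\theta_j|$.

Jana, Fan and Kulkarni [1] ask for provable initialization and optimal mislabeling under general, possibly heavy-tailed noise. They treat bounded $k$ and $d$ and leave the growing case open. Liu and Li [6] ask, for Gaussian noise, whether every clusterable mixture can be clustered in polynomial time. We answer this question for every noise law, up to a factor $\log^2k$ relative to the nearest-centroid rule. As in [6], the algorithm may draw samples from $D$.

### 1.1 Previous results

For this summary, take equal weights and noise of unit scale in every direction.

**Unknown noise.**

- The algorithm of [1] takes time exponential in $k$. Its tail condition concerns $|W|$, so the required separation also grows with $d$.
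- For bounded covariance, separation $\tilde O(\sqrt k)$ suffices [5].
- Sum-of-squares methods handle separation $k^\gamma$ in time $d^{\mathrm{poly}(1/\gamma)}$ when the moments are certifiably bounded [2, 3]. This includes all sub-Gaussian laws [4].
- Statistical query algorithms need complexity $d^{\Omega(1/\gamma)}$ at separation $k^\gamma$, even for Gaussian noise with unknown covariance $\preceq I$ [10]. So some knowledge of the noise appears necessary for our goal.

**Known noise.**

- Liu and Li [6] obtain polynomial time when $D$ satisfies a Poincaré inequality, $\Delta\ge\log^{1+c}k$ and $\operatorname{diam}\Theta\le\mathrm{poly}(\Delta)$. For Gaussians they need only $\Delta\ge\log^{1/2+c}k$.
- For Gaussians with $\operatorname{diam}\Theta=O(\Delta)$, Diakonikolas and Kane [7] reach separation $O(\sqrt{\log k})$.
- Do and Dao [8] learn the density of any Gaussian location mixture in polynomial time, using a cover of the means of radius $O(\sqrt{\log(dk)})$. They split each Gaussian observation into independent views, which is not possible for general noise.
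- Kalavasis, Kothari, Li and Zampetakis [9] handle laws whose characteristic function decays at most polynomially. They use frequencies as large as $d^{5/2}\log k/\Delta$. Their condition excludes Student's $t$, the Cauchy law, and any law convolved with a Gaussian.

### 1.2 New results

Call $\sigma>0$ a *scale* of $D$ if
$$\mathbb P(|\langle W,u\rangle|>\sigma)\le 0.01\quad\text{for every unit vector }u.$$
Every law has a scale. If second moments exist, any $\sigma\ge10\|\mathbb EWW^\top\|^{1/2}$ is one.

Let $L\ge1$ satisfy $\pi_j\ge e^{-L}$ for all $j$, so that $k\le e^L$. For equal weights one can take $L=O(\log k)$. The algorithm is given $L$ and $\sigma$, and need not know $k$.

An algorithm is *efficient* if it uses $(de^L)^{O(1)}$ samples and operations and succeeds with probability at least $1-e^{-L}$. We count real arithmetic operations. Elementary functions, Gaussian sampling and symmetric eigendecomposition are polynomial-time primitives.

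**Theorem 1.** There is an absolute constant $C$ with the following property. Let $D$ be any law with scale $\sigma$, and let $\varepsilon\ge e^{-L}\sigma$ be given. Suppose that for every $i$,
$$\mathbb P\left(|\langle W,\theta_j-\theta_i\rangle|\le\frac{|\theta_j-\theta_i|^2+\varepsilon^2}{CL^2}\ \text{ for all }j\right)\ge\frac34. \tag{1}$$
Then an efficient algorithm outputs at most $k$ points within Hausdorff distance $\varepsilon$ of $\Theta$.

The term $\varepsilon^2$ only weakens the hypothesis. Without it, the event in (1) says exactly that $\theta_i$ is a nearest centroid to both points $\theta_i\pm\frac12CL^2W$. There is no bound on the diameter of $\Theta$.

**Corollary 2.** Let $\tau>0$ satisfy $\mathbb P(\max_{j\le k}|\langle W,u_j\rangle|>\tau)\le0.01$ for all unit vectors $u_1,\dots,u_k$. Given $\tau$, an efficient algorithm achieves the following.

(a) With no separation assumption, it finds $\Theta$ to Hausdorff distance $CL^2\tau$.

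(b) If $\Delta\ge CL^2\tau$, it finds every centroid to within $e^{-L}\tau$. Assigning a fresh observation to the nearest estimate mislabels it with probability at most $\Psi(\Delta/2-2e^{-L}\tau)$, where
$$\Psi(x)=\sup_{|u_1|=\dots=|u_k|=1}\mathbb P\Big(\max_j\langle W,u_j\rangle\ge x\Big).$$

The corresponding bound for the true centroids is $\Psi(\Delta/2)$. Since $\Psi(x)\le\mathbb P(|W|\ge x)$, part (b) gives the mislabeling rate of [1] without its factor $k^2$.

The next theorem does not require the mixture to be clusterable. The main case is $s=1$.

**Theorem 3.** For every $K\ge1$ there is $C_K$ with the following property. Let $D$ be any law with scale $\sigma$. Let the noise be a sum of $s\le L$ independent draws from $D$, with $s$ known. Let $R\ge\max(\operatorname{diam}\Theta,\ C_K\sigma L)$ be given. Then an efficient algorithm, with exponent depending on $K$, outputs at most $k$ points within Hausdorff distance $R/K$ of $\Theta$. Under the promise $\Delta\ge R/K$, the error is at most $e^{-L}R/K$.

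For equal weights, the following separations therefore suffice in polynomial time.

| Noise | Arbitrary $\Theta$ | $\operatorname{diam}\Theta=O(\Delta)$ |
|---|---|---|
| Sub-Gaussian vector times any random scalar (multivariate $t$, Cauchy) | $O(\log^{5/2}k)$ | $O(\log k)$ |
| Sub-exponential marginals (isotropic log-concave laws) | $O(\log^3k)$ | $O(\log k)$ |
| Bounded $p$-th marginal moments, $p>0$ | $O(k^{1/p}\log^2k)$ | $O(\log k)$ |
| Any law | $O(\tau\log^2k)$ | $O(\sigma\log k)$ |

Suppose the noise is centered and infinitely divisible with covariance $\preceq I$. Its $\lfloor L\rfloor$-th convolution root then has scale $O(L^{-1/2})$. Given samples from that root, Theorem 3 needs only separation $O(\sqrt{\log k})$. This extends the Gaussian theorem of [7] to all such laws.

**Proposition 4.** There is a law $D$ on $\mathbb R$ with the following property. For all integers $n\ge1$ and all $R>0$, there are two mixing measures on $[0,R]$, with all weights at least $e^{-4n}$, such that:

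- their supports are at Hausdorff distance $R/2$;
- the two laws of $Y$ are within total variation distance $(eR/n)^n$.

Taking $L=4n$, we see that resolution $o(\sigma L)$ requires $e^{\omega(L)}$ samples. So the condition $R\ge C_K\sigma L$ has the optimal order, and $L^2$ in Theorem 1 cannot be replaced by $o(L)$.

**Limitations.** Unlike [1], we need noise samples and do not treat adversarial outliers. The polynomial exponents are large. For Gaussian and Poincaré noise, the specialized results above have smaller powers of $\log k$ than Theorem 1 in the regimes where they apply.

### 1.3 Method

We compress moment tensors one factor at a time, following [6, 7]. Those papers control the resulting polynomials through the Frobenius norms of their coefficients. This requires strong concentration of the noise. We replace that step with three arguments.

1. After small eigenvalues are discarded, a change of basis turns each compressed factor into a compression of a multiplication operator, up to a small error. This gives dimension-free operator bounds (Lemma 11).
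2. These bounds let us replace the polynomials by bounded functions $u^*e^{\mathrm iH(x)}v$, where $H(x)$ is a Hermitian matrix. We deconvolve such functions from arbitrary noise with no loss in the dimension (Lemma 7).
3. A bounded analytic window isolates the centroids near a current estimate (Lemma 8 and Section 5). This lets us halve the error repeatedly.

Lemma 5 is a form of the Nikishin–Maurey factorization [11]. The proof of Lemma 7 is inspired by the hybrid argument of [12]. Localization combined with an approximate inverse of the noise appears in population recovery [13], and localization around current estimates appears in [8].

**Notation.** We write $|\cdot|$ for Euclidean and Frobenius norms, $\|\cdot\|$ for the operator norm, and $\mathrm i=\sqrt{-1}$.

## 2. Deconvolution

In this section $W\sim D$ has scale $\sigma$, and $Tf(y)=\mathbb Ef(y+W)$.

**Lemma 5.** We have $\mathbb P(|W|>7\sigma\sqrt d)\le0.02$. Moreover $D=D_0+D_1$ for nonnegative measures such that $D_0$ has bounded support,
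$$\int ww^\top dD_0\preceq49\sigma^2I,\qquad D_1(\mathbb R^d)\le0.03.$$

*Proof.* Let $Q\succeq0$ have trace one, and let $g\sim N(0,Q)$ be independent of $W$. Markov's inequality gives $\mathbb P(|g|>2)\le1/4$. If $w^\top Qw>49\sigma^2$, then
$$\mathbb P(|\langle w,g\rangle|\le2\sigma)\le\frac{4}{7\sqrt{2\pi}}<\frac14 .$$
For such $w$ we therefore have $|\langle w,g\rangle|>\sigma|g|$ with probability at least $1/2$. Since $\mathbb P(|\langle W,g\rangle|>\sigma|g|)\le0.01$, it follows that
$$\mathbb P(W^\top QW>49\sigma^2)\le0.02.$$
Taking $Q=I/d$ proves the first claim.

Fix a ball of $D$-measure at least $0.99$. Let $\mathcal X$ be the set of $[0,1]$-valued functions $\chi$ that vanish outside this ball and satisfy $\mathbb E\chi(W)\ge0.97$. This set is convex and weakly compact in $L^2(D)$.

By the last display, each $Q$ admits $\chi\in\mathcal X$ with $\mathbb E[\chi(W)W^\top QW]\le49\sigma^2$. This expression is bilinear and separately continuous in $(\chi,Q)$. By the minimax theorem, one $\chi$ works for all $Q$. Take $D_0=\chi D$. ∎

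Call a bounded continuous function $f$ *$N$-regular* if
$$\|(I-T)^af\|_\infty\le2\cdot0.7^a\qquad(0\le a\le N).$$

**Lemma 6.** Let the noise in $Y$ be a sum of $s$ independent draws from $D$. Let $0<\eta<1$ and $N=\lceil11s+5\log(4/\eta)\rceil$. If $f$ is $N$-regular, then $\int f\,d\nu$ can be estimated to within $\eta$, with failure probability $\delta$, using $(e^s/\eta)^{O(1)}\log(2/\delta)$ samples and evaluations of $f$.

*Proof.* Expanding $I=(T+(I-T))^N$ gives
$$I=T^sq(T)+\sum_{b<s}\binom NbT^b(I-T)^{N-b},\qquad q(x)=\sum_{b=s}^N\binom Nbx^{b-s}(1-x)^{N-b}.$$
The operator $T$ is a contraction in the supremum norm. So the sum over $b<s$, applied to $f$, is bounded by
$$2\sum_{b<s}\binom Nb0.7^{N-b}\le2\cdot10^s(0.1+0.7)^N\le\eta/2.$$

Write $q(x)=\sum_aq_ax^a$, and note that $\sum_a|q_a|\le3^N$. With fresh draws $W_1,W_2,\dots$ from $D$, the statistic
$$\sum_aq_af(Y+W_1+\dots+W_a)$$
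has mean $\int T^sq(T)f\,d\nu$ and modulus at most $2\cdot3^N$. Average independent copies and apply Hoeffding's inequality. ∎

Every use of Lemma 6 takes fresh samples, so $f$ may depend on earlier answers. Its cost is logarithmic in $1/\delta$, so we can make the total failure probability of all uses negligible.

A *pencil* is a matrix-valued linear map $A(x)=\sum_{l=1}^dx_lA_l$. Its *width* is
$$\operatorname{wd}(A)=\max\Big(\Big\|\sum_lA_l^*A_l\Big\|,\ \Big\|\sum_lA_lA_l^*\Big\|\Big)^{1/2}.$$
Width is a norm. It satisfies $\|A(x)\|\le\operatorname{wd}(A)|x|$ and $\operatorname{wd}(A)^2\le\sum_l|A_l|^2$.

A *wave* is a function $u^*e^{\mathrm iH(x)}v$, where $H$ is a Hermitian pencil and $|u|,|v|\le1$. Its width is that of $H$. Waves are bounded by $1$. The matrices $H_l$ need not commute.

**Lemma 7.** Every translate of a wave of width at most $B=1/(20\sigma)$ is $N$-regular for every $N$.

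*Proof.* We use only the decomposition in Lemma 5, and we may assume that both parts have finite support. Indeed, partition the support of $D_0$ into small cells and move the mass of each cell to its barycenter. This does not increase the second moment matrix. Approximate $D_1$ weakly by finitely supported measures of the same mass. For bounded continuous $f$, each value $(I-T)^af(y)$ converges under these approximations. So write $D_0=\sum_ap_a\delta_{w_a}$.

A *chain* is a scalar function
$$g(y)=K_ne^{\mathrm iH_n(y)}K_{n-1}\cdots K_1e^{\mathrm iH_1(y)}K_0 .$$
Here the $K_q$ are rectangular matrices of norm at most $1$. Each $H_q$ is a constant Hermitian matrix plus a Hermitian pencil $\dot H_q$ of width $b_q$, and $\sum_qb_q\le B$.

Let $\mathcal K$ be the pointwise closure of the convex hull of all chains. Its members are bounded by $1$. It is closed under translation and under multiplication by scalars of modulus at most $1$. It suffices to prove $(T-I)\mathcal K\subseteq0.7\,\mathcal K$. Since $D$ has finite support, it is enough to check this on a chain $g$.

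Telescope $g(y+w)-g(y)$. In the $q$-th term, the factors to the left of position $q$ are evaluated at $y+w$ and those to the right at $y$. At position $q$ use Duhamel's formula:
$$e^{\mathrm iH_q(y+w)}-e^{\mathrm iH_q(y)}=\int_0^1e^{\mathrm i(1-t)H_q(y+w)}\;\mathrm i\dot H_q(w)\;e^{\mathrm itH_q(y)}\,dt.$$

Fix $q$ and $t$, set $w=w_a$, and sum with weights $p_a$. The sum is a single matrix product, obtained as follows.

- Replace $K_n$ by the block row $(\sqrt{p_a}K_n)_a$, which has norm at most $1$.
- Replace every other factor to the left of $\mathrm i\dot H_q(w_a)$ by its direct sum over $a$. The linear part of $\bigoplus_aH_{q'}(y+w_a)$ is $I\otimes\dot H_{q'}(y)$, so widths do not change.
- Replace $\mathrm i\dot H_q(w_a)$ by the block column $J=(\mathrm i\sqrt{p_a}\,\dot H_q(w_a))_a$.

The matrix $49\sigma^2I-\sum_ap_aw_aw_a^\top$ is a sum of terms $zz^\top$, and each $\dot H_q(z)^2$ is positive semidefinite. Hence
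$$J^*J=\sum_ap_a\dot H_q(w_a)^2\preceq49\sigma^2\sum_l\dot H_q(e_l)^2,\qquad\text{so}\quad\|J\|\le7\sigma b_q .$$
The $q$-th exponential has been split into two, of widths $(1-t)b_q$ and $tb_q$, so the total width is unchanged. The product is therefore $7\sigma b_q$ times a chain.

Integrating over $t$ and summing over $q$ gives
$$\sum_ap_a\big(g(\cdot+w_a)-g\big)\in7\sigma B\,\mathcal K=0.35\,\mathcal K.$$
The contribution of $D_1$ lies in $0.06\,\mathcal K$. Thus $(T-I)g\in0.41\,\mathcal K$. ∎

**Lemma 8.** Let $S\subseteq\mathbb R^d$ be convex and symmetric, with $\mathbb P(W\in S)\ge0.7$. Suppose $f$ is holomorphic near the tube $\mathbb R^d+10\,\mathrm iNS$ and bounded by $2$ on it. Then $f$ is $N$-regular.

*Proof.* Put $\nabla_wf=f(\cdot+w)-f$. These operators commute, and $(T-I)^af=\mathbb E\,\nabla_{W_1}\cdots\nabla_{W_a}f$.

Let $w_1,\dots,w_b\in S$ with $b\le N$. The function $z\mapsto f(y+\sum_jz_jw_j)$ is holomorphic and bounded by $2$ on the polydisc of radius $10$ about any real point. Cauchy's estimate bounds its mixed derivative $\partial_1\cdots\partial_b$ by $2\cdot10^{-b}$ at real points. Integrating over $[0,1]^b$ gives
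$$\|\nabla_{w_1}\cdots\nabla_{w_b}f\|_\infty\le2\cdot10^{-b}.$$
Each further difference in a direction outside $S$ costs at most a factor $2$. By independence, $\|(T-I)^af\|_\infty\le2(0.1+2\cdot0.3)^a$. ∎

## 3. Finding the atoms of a measure on the unit ball

Throughout this section $\ell\ge1$ and $d,k\le e^\ell$. We consider an unknown measure
$$\mu=\sum_{j\le k}q_j\delta_{x_j},\qquad q_j\ge0,\quad\sum_jq_j\le1,\quad|x_j|\le1,$$
and the norm
$$|w|_*=\max_j|\langle w,x_j\rangle|+e^{-\ell}|w|.$$

A pencil $A$ is *$b$-tame* if $\operatorname{wd}(A)\le b$ and $\|A(w)\|\le b|w|_*$ for all $w\in\mathbb R^d$. Theorem 3 will use the first bound and Theorem 1 the second.

For an integer $\Lambda\ge1$, a *$\Lambda$-oracle* takes a wave $f$ whose pencil is $\Lambda$-tame and returns $\int f\,d\mu$ to within $e^{-\Lambda}$. The algorithm does not know $|\cdot|_*$, so we must prove that its queries are tame.

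A point $c$ is *$r$-certified* for the points $x_j$ if some probability vector $a$ satisfies
$$\sum_ja_j|x_j-c|^2\le r^2,\qquad\Big|c-\sum_ja_jx_j\Big|\le e^{-\ell}r. \tag{2}$$
In particular, $c$ is then within $r$ of some $x_j$.

**Proposition 9.** For every $\kappa\in(0,1]$ there is $C_\kappa\ge1$ with the following property. Let $\Lambda=\lceil C_\kappa\ell\rceil$ and $\gamma\in[e^{-\ell},\kappa]$. Assume that no distance $|x_i-x_j|$ lies in $(\gamma,\kappa]$; this is automatic when $\gamma=\kappa$.

Given a $\Lambda$-oracle, one can compute a list of points in time $e^{O_\kappa(\ell)}$ such that, with probability at least $1-e^{-\ell}$:

- every listed point is $3\gamma$-certified;
- every $x_j$ with $q_j\ge e^{-\ell}$ is within $2\gamma$ of a listed point.

### 3.1 From waves to moments

**Lemma 10.** Let $p(x)=A_m(x)\cdots A_1(x)$ be a scalar-valued product of given real $2$-tame pencils. Then $4\Lambda+1$ queries to a $\Lambda$-oracle determine $\int p\,d\mu$ to within $2\cdot13^me^{-\Lambda}$.

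*Proof.* Let $A$ be the block matrix with $A_1,\dots,A_m$ immediately below the diagonal and zeros elsewhere. It is $2$-tame, so $H=(A+A^\top)/8$ is $\frac12$-tame. In particular, $\|H(x)\|\le1/2$ for $|x|\le1$. The bottom left entry of $H(x)^m$ is $8^{-m}p(x)$.

Write $(\arcsin z)^m=\sum_ac_az^a$. The coefficients are nonnegative and sum to $(\pi/2)^m$. For real $|z|\le1/2$,
$$\Big|z^m-\sum_{a\le2\Lambda}c_a\sin^az\Big|\le(\pi/2)^m4^{-\Lambda}.$$
The truncated sum equals $\sum_{|b|\le2\Lambda}c'_be^{\mathrm ibz}$ with $\sum_b|c'_b|\le(\pi/2)^m$.

Substitute $H(x)$ for $z$. Each pencil $bH$ is $\Lambda$-tame, so the oracle integrates the bottom left entry of $e^{\mathrm ibH(x)}$. The total error is at most $(4\pi)^m(4^{-\Lambda}+e^{-\Lambda})$. ∎

Let $\mathcal M_m=\int x^{\otimes m}d\mu$.

**Lemma 11.** Let $n\ge1$ and $0<\lambda\le1/2$, and suppose $e^{-\Lambda}\le\lambda^2e^{-5\ell}13^{-2n}$. Using a $\Lambda$-oracle and time $\mathrm{poly}(e^\ell,n,\Lambda)$, one can compute vectors $z_m$ and pencils $B_m$ of size at most $k\times k$ such that the tensors
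$$\widehat{\mathcal M}_m[u_m,\dots,u_1]=z_m^\top B_m(u_m)\cdots B_1(u_1)$$
satisfy $|\widehat{\mathcal M}_m-\mathcal M_m|\le\sqrt{3km\lambda}+\lambda$ for $0\le m\le n$.

*Proof.* **Construction.** Set $f_0=1$ and $\Sigma_0=1$. Given a vector $f_{m-1}$ of at most $k$ polynomials, put
$$v_m(x)=x\otimes f_{m-1}(x),\qquad S_m=\int v_mv_m^\top d\mu .$$
We show below that the oracle supplies a real symmetric matrix $\widehat S_m$ with
$$|\widehat S_m-S_m|\le\lambda e^{-\ell}. \tag{3}$$

Let $\Sigma_m$ be the diagonal matrix of the eigenvalues of $\widehat S_m$ that exceed $2\lambda$. There are at most $k$ of them, because $S_m$ has rank at most $k$. Let the columns of $U_m$ be corresponding orthonormal eigenvectors. Define
$$B_m(x)=U_m^\top(x\otimes I),\qquad f_m(x)=B_m(x)f_{m-1}(x)=U_m^\top v_m(x).$$
If no eigenvalue is retained, this and all later $f_m$ are zero and no more queries are needed. The accuracy argument below still applies.

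**Tameness.** We claim that if (3) holds up to step $m$, then
$$A_m(x)=\Sigma_m^{1/2}B_m(x)\Sigma_{m-1}^{-1/2}$$
is $2$-tame.

Let $V_m$ map a vector $u$ to the function $\langle u,\Sigma_m^{-1/2}f_m\rangle\in L^2(\mu)$. Then $\|V_0\|\le1$. For $m\ge1$, (3) and $\Sigma_m\succeq2\lambda I$ give
$$V_m^*V_m=\Sigma_m^{-1/2}U_m^\top S_mU_m\Sigma_m^{-1/2}\preceq\tfrac32I.$$

Let $X(w)$ be multiplication by $\langle w,x\rangle$ on $L^2(\mu)$. This pencil is $1$-tame. Indeed, $\sum_lX(e_l)^2$ is multiplication by $|x|^2\le1$, and $\|X(w)\|\le\max_j|\langle w,x_j\rangle|$.

We have $\Sigma_mU_m^\top=U_m^\top\widehat S_m$ and $U_m^\top S_m(w\otimes I)=\int\langle w,x\rangle f_mf_{m-1}^\top d\mu$. Therefore
$$A_m(w)=V_m^*X(w)V_{m-1}+E(w),\qquad E(w)=\Sigma_m^{-1/2}U_m^\top(\widehat S_m-S_m)\big(w\otimes\Sigma_{m-1}^{-1/2}\big).$$
The first term is $\frac32$-tame. For the second,
$$\Big(\sum_l|E(e_l)|^2\Big)^{1/2}\le\frac{\lambda e^{-\ell}}{2\lambda}=\frac{e^{-\ell}}2,$$
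so $E$ is $\frac12$-tame. This proves the claim.

**Queries.** We prove (3) by induction on $m$. By the claim, the factors in
$$f_{m-1}(x)=\Sigma_{m-1}^{-1/2}A_{m-1}(x)\cdots A_1(x)$$
are $2$-tame. The scalar pencil $e^{-\ell}x_l$ is $1$-tame. So each entry of $v_mv_m^\top$ is a product of $2m$ known $2$-tame pencils, times a known number at most $e^{2\ell}/(2\lambda)$.

Lemma 10 integrates each entry with error at most $\lambda e^{-3\ell}$. The matrix has at most $e^{2\ell}$ rows. Taking real parts and symmetrizing gives (3). In the same way we obtain $z_m$ with $|z_m-\int f_m\,d\mu|\le\lambda$.

**Accuracy.** We have $f_m(x)=\Gamma_mx^{\otimes m}$, where $\Gamma_0=1$ and $\Gamma_m=U_m^\top(I\otimes\Gamma_{m-1})$ has orthonormal rows. Put
$$\beta_m=\int\big|(I-\Gamma_m^\top\Gamma_m)x^{\otimes m}\big|^2d\mu=\int\big(|x|^{2m}-|f_m|^2\big)\,d\mu .$$
With $P=I-U_mU_m^\top$,
$$|x|^{2m}-|f_m|^2=|x|^2\big(|x|^{2m-2}-|f_{m-1}|^2\big)+|Pv_m|^2 .$$
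The matrix $PS_mP$ has rank at most $k$ and satisfies $0\preceq PS_mP\preceq3\lambda I$. Hence $\beta_m\le\beta_{m-1}+3k\lambda$, and so $\beta_m\le3km\lambda$.

Since $\widehat{\mathcal M}_m=\Gamma_m^\top z_m$, Cauchy–Schwarz gives $|\widehat{\mathcal M}_m-\mathcal M_m|\le\sqrt{\beta_m}+\lambda$. ∎

### 3.2 Proof of Proposition 9

We use the moments to compute posterior means in an artificial Gaussian experiment. Expanding a Gaussian likelihood ratio in implicit moments is also used in [7]. Constants in this proof depend only on $\kappa$.

Let $t=100\ell/\kappa^2$. For $g\in\mathbb R^d$ and $b=0,1,2$, define
$$p_j(g)=q_je^{\sqrt t\langle g,x_j\rangle-t|x_j|^2/2},\qquad Z_b(g)=\sum_jp_j(g)\,x_j^{\otimes b}.$$
Under the probability vector $p_j/Z_0$, the points $x_j$ have mean $c=Z_1/Z_0$ and total variance $v=\operatorname{tr}Z_2/Z_0-|c|^2$.

**Step 1: random points find every heavy atom.** Fix $j$ with $q_j\ge e^{-\ell}$. Let $E_j$ be the set of $g$ such that
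$$Z_0(g)\ge e^{-\ell}\quad\text{and}\quad\sum_i\frac{p_i(g)}{Z_0(g)}|x_i-x_j|^2\le2\gamma^2 .$$
On $E_j$ we have $|c-x_j|\le\sqrt2\gamma$ and $v\le2\gamma^2$.

First take $g=\sqrt t\,x_j+g_0$ with $g_0\sim N(0,I)$. With probability at least $1/2$ we have $\langle g_0,x_j\rangle\ge0$, and then $Z_0\ge p_j\ge q_j$. Also
$$\frac{p_i}{p_j}=\frac{q_i}{q_j}\exp\Big(\sqrt t\langle g_0,x_i-x_j\rangle-\frac t2|x_i-x_j|^2\Big).$$
Except with probability $ke^{-t\kappa^2/32}\le1/4$, the exponent is at most $-t\kappa^2/4=-25\ell$ for all $i$ with $|x_i-x_j|>\kappa$. Those $i$ then contribute at most $4e^{-24\ell}\le\gamma^2$ to the sum. All other $i$ satisfy $|x_i-x_j|\le\gamma$. So $E_j$ has probability at least $1/4$ under $N(\sqrt t\,x_j,I)$.

The density of this law with respect to $N(0,I)$ has second moment at most $e^t$. By Cauchy–Schwarz, $E_j$ has probability at least $e^{-t}/16$ under $N(0,I)$.

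Draw $n_1=\lceil16e^t(2\ell+1)\rceil$ independent points $g\sim N(0,I)$. With probability at least $1-e^{-\ell}/2$, they hit $E_j$ for every $j$ with $q_j\ge e^{-\ell}$.

**Step 2: estimating $Z_b$.** Let $\zeta=g+\mathrm ig'$, with $g,g'$ independent standard Gaussian vectors. Put
$$F_b(\zeta)=\int e^{\sqrt t\,\zeta^\top x}x^{\otimes b}d\mu=\sum_{m\ge0}\frac{t^{m/2}}{m!}\mathcal M_{m+b}[\zeta^{\otimes m}],$$
where the brackets contract $m$ indices. Then $Z_b(g)=\mathbb E_{g'}F_b(\zeta)$ and $\mathbb E|F_b|^2\le e^{2t}$.

Define $\widehat F_b$ by keeping the terms with $m\le n$ and substituting the tensors of Lemma 11, computed up to order $n+2$. Let $\delta$ bound their errors. Each entry of $\widehat F_b$ is evaluated by matrix multiplication.

The monomials $\zeta^\alpha$ are orthogonal, with $\mathbb E|\zeta^\alpha|^2=2^m\alpha!$ in degree $m$. In $X[\zeta^{\otimes m}]$, the coefficient of $\zeta^\alpha$ is a sum of $m!/\alpha!$ slices of the tensor $X$. Hence $\mathbb E|X[\zeta^{\otimes m}]|^2\le2^mm!\,|X|^2$, and different degrees are orthogonal. Since $|\mathcal M_m|\le1$,
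$$\mathbb E|\widehat F_b-F_b|^2\le\delta^2e^{2t}+\sum_{m>n}\frac{(2t)^m}{m!}\le\delta^2e^{2t}+2^{-n}e^{4t}.$$

Let $\widehat Z_b(g)$ be the real part of the average of $\widehat F_b(g+\mathrm ig')$ over $n_2$ independent draws of $g'$. Then
$$\mathbb E|\widehat Z_b-Z_b|^2\le2\big(\delta^2e^{2t}+2^{-n}e^{4t}+e^{2t}/n_2\big).$$
Choose $n=O(\ell)$ and $n_2,1/\delta=e^{O(\ell)}$ large enough. By Markov's inequality and a union bound, with probability at least $1-e^{-\ell}/2$,
$$|\widehat Z_b-Z_b|\le e^{-4\ell}/16\qquad(b=0,1,2) \tag{4}$$
at all $n_1$ points. Lemma 11 achieves this $\delta$ with $\lambda=e^{-O(\ell)}$ and $\Lambda=O(\ell)$. This determines $C_\kappa$.

**Step 3: the list.** Compute $\hat c$ and $\hat v$ from the $\widehat Z_b$ by the formulas for $c$ and $v$. List $\hat c$ whenever $\widehat Z_0\ge e^{-\ell}/2$ and $\hat v\le3\gamma^2$.

Suppose $\widehat Z_0\ge e^{-\ell}/2$. Since $|Z_b|\le Z_0$, (4) gives $|\widehat Z_b/\widehat Z_0-Z_b/Z_0|\le e^{-3\ell}/4$. Therefore
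$$|\hat c-c|\le e^{-\ell}\gamma,\qquad|\hat v-v|\le(\sqrt d+3)e^{-3\ell}/4\le\gamma^2 .$$
A listed point thus has $v\le4\gamma^2$, and $a_j=p_j/Z_0$ shows that it is $3\gamma$-certified. If $g\in E_j$, then $\hat c$ is listed and $|\hat c-x_j|\le2\gamma$. ∎

## 4. Dimension reduction and a first list

**Lemma 12.** Let the noise be a sum of $s\le L$ independent draws from a law of scale $\sigma$. Let $0<\eta<1$ and $r_0=100de^L\sigma$. In time $(de^L/\eta)^{O(1)}$, with probability at least $1-e^{-L}/4$, one can compute:

(a) a linear subspace of dimension at most $e^{6L}$ that is within $\eta\sigma$ of every $\theta_j$;

(b) a list of points such that every $\theta_j$ is within $r_0$ of the list, and every listed point $c$ admits a probability vector $a$ with
$$\sum_ja_j|\theta_j-c|^2\le r_0^2,\qquad\Big|c-\sum_ja_j\theta_j\Big|\le\eta\sigma .$$

*Proof.* Rescale so that $\sigma=1$. By Lemma 5, an observation falls within $7s\sqrt d$ of $\theta_j$ with probability at least $e^{-L}0.98^s\ge e^{-2L}$. Draw $n_0=\lceil e^{2L}(2L+3)\rceil$ observations. Except with probability $e^{-L}/8$, each centroid is that close to one of them.

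Put $h=1/(40s\sqrt d)$ and
$$\psi(z)=\prod_{l=1}^d\frac{\sin(hz_l)}{hz_l}.$$
The functions $\psi(z)$ and $hz_l\psi(z)$ are averages of unimodular multiples of characters $e^{\mathrm i\langle\xi,z\rangle}$ with $\xi\in[-h,h]^d$. A product of two of them is therefore an average of waves of width at most $2h\sqrt d\le1/20$.

For a drawn point $y$, put $z_j=\theta_j-y$ and $p_j=\pi_j\psi(z_j)^2$. By Lemmas 6 and 7, we can estimate
$$m_b=\sum_jp_jz_j^{\otimes b}\qquad(b=0,1,2)$$
to any inverse-polynomial accuracy $\eta'$. If $|z_j|\le7s\sqrt d$, then $\psi(z_j)\ge1-h^2|z_j|^2/6\ge0.99$, so $p_j\ge0.9e^{-L}$.

(a) Take the span of all drawn points $y$ and the leading $\min(d,\lfloor e^L\rfloor)$ eigenvectors of each estimate $\hat m_2$. Its dimension is at most $n_0(e^L+1)\le e^{6L}$.

Let $P$ project onto the orthogonal complement of the eigenvectors chosen for one $y$. Since $m_2$ has rank at most $e^L$,
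$$p_j|Pz_j|^2\le\|Pm_2P\|\le2\eta'.$$
Apply this to a point $y$ close to $\theta_j$, with $\eta'$ small enough.

(b) For each $y$ with $\hat m_0\ge e^{-L}/2$, list $c=y+\hat m_1/\hat m_0$, and put $a_j=p_j/m_0$. For small enough $\eta'$, we have $m_0\ge e^{-L}/4$ and $|c-\sum_ja_j\theta_j|\le\eta$. Since $|z|^2\psi(z)^2\le d/h^2$,
$$\sum_ja_j|z_j|^2\le4e^Ld/h^2\le(80de^L)^2 .$$
The right side bounds both the variance under $a$ and the squared distance from $y$ to $\sum_ja_j\theta_j$. The remaining claims follow from the triangle inequality. ∎

An *$r$-cover* is a set of at most $k$ points, each $r$-certified for $\Theta$ in the sense of (2), such that every centroid is within $r$ of one of them. An $r$-cover is within Hausdorff distance $r$ of $\Theta$.

**Pruning.** Suppose a list consists of $r$-certified points and every centroid is within $r$ of it. Take a maximal sublist with pairwise distances greater than $2r$. No two of its points are within $r$ of the same centroid, so it has at most $k$ points. It is therefore a $3r$-cover.

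## 5. Proof of Theorem 1

Set $\kappa=1/100$ and $r_*=\varepsilon/2$. Let $\ell=C_0L$, where $C_0\ge6$ is an absolute constant chosen below. Take $\Lambda$ from Proposition 9, and take $N$ from Lemma 6 with $s=1$ and accuracy $e^{-2\Lambda}$. Put
$$M=240N\Lambda .$$
Then $M\le C_1\ell^2$, with $C_1$ independent of $C_0$. Once $C_0$ is fixed, choose the constant in (1) so that $CL^2\ge10M$.

**Step 1: reduce the dimension.** Apply Lemma 12(a) with $\eta=e^{-2L}/(200M\sqrt d)$. Let $P$ be the orthogonal projection onto the resulting subspace. It moves each centroid by at most $\eta\sigma\le r_*/2$.

Suppose the event in (1) holds and $|W|\le7\sigma\sqrt d$. Then
$$|\langle PW,P(\theta_j-\theta_i)\rangle|\le\frac{|P(\theta_j-\theta_i)|^2+5r_*^2}{10M}+14\eta\sigma^2\sqrt d\le\frac{|P(\theta_j-\theta_i)|^2+r_*^2}{M}.$$

Project all further observations and noise samples, and keep the same notation for the projected model. Now $d\le e^{6L}$, and $\sigma$ is still a scale. It suffices to find an $r_*$-cover in this model.

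Define the symmetric convex sets
$$S_i=\Big\{w:\ |w|\le7\sigma\sqrt d,\ \ |\langle w,\theta_j-\theta_i\rangle|\le\frac{|\theta_j-\theta_i|^2+r_*^2}M\ \text{ for all }j\Big\}.$$
Lemma 5, applied before and after projection, gives $\mathbb P(W\in S_i)\ge0.75-0.04>0.7$.

Take $C_0$ large enough that $14C_1\ell^2e^{4L}\le e^\ell$ for all $L\ge1$. Since $r_*\ge e^{-L}\sigma/2$, we get
$$e^{-\ell}|w|\le r_*/M\qquad(w\in S_i). \tag{5}$$

Lemma 12(b) with $\eta=e^{-\ell}$, followed by pruning, gives a cover of radius at most $300e^{7L}\sigma$. We now show how to turn an $r$-cover $\mathcal C$ with $r\ge r_*$ into an $(r/2)$-cover. Repeating this $O(L)$ times proves the theorem.

**Step 2: a window.** Fix $c\in\mathcal C$. Let $F=\{c'\in\mathcal C:|c'-c|\ge4r\}$, and define
$$h_{c'}(y)=\frac{\langle y-c,\,c'-c\rangle}{|c'-c|^2},\qquad\phi(y)=\Big(1+\sum_{c'\in F}e^{8\Lambda(h_{c'}(y)-1/2)}\Big)^{-1}.$$

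- If $|\theta_j-c|\le r$, then $h_{c'}(\theta_j)\le1/4$ for all $c'\in F$. Hence $\phi(\theta_j)\ge(1+ke^{-2\Lambda})^{-1}\ge1/2$.
- If $|\theta_j-c|>5r$, then a cover point $c'$ within $r$ of $\theta_j$ belongs to $F$ and has $h_{c'}(\theta_j)\ge3/4$. Hence $\phi(\theta_j)\le e^{-2\Lambda}$.

Define a measure on the unit ball by
$$\mu=\sum_{j:\,|\theta_j-c|\le5r}\pi_j\phi(\theta_j)\,\delta_{x_j},\qquad x_j=\frac{\theta_j-c}{5r}.$$
Given a wave $f$, put $g(y)=\phi(y)f\big((y-c)/(5r)\big)$. The second property of the window gives
$$\Big|\int g\,d\nu-\int f\,d\mu\Big|\le e^{-2\Lambda}. \tag{6}$$

**Step 3: a $\Lambda$-oracle for $\mu$.** We show that $g$ is $N$-regular whenever the pencil $H$ of $f$ is $\Lambda$-tame.

Since $c$ is certified, some $\theta_i$ is within $r$ of $c$. Let $w\in S_i$, and let $b$ be any $r$-certified point, with probability vector $a$. By (2) and (5),
$$|\langle w,b-\theta_i\rangle|\le\sum_ja_j\frac{|\theta_j-\theta_i|^2+r^2}M+e^{-\ell}r|w|\le\frac{(|b-c|+2r)^2+2r^2}M.$$
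The last step uses $\big(\sum_ja_j|\theta_j-\theta_i|^2\big)^{1/2}\le r+|b-\theta_i|$. Combining this with the case $b=c$ gives
$$|\langle w,b-c\rangle|\le\frac{(|b-c|+2r)^2+8r^2}M .$$

Every cover point and every centroid is $r$-certified. Apply the last bound to each $c'\in F$ and to the centroids within $5r$ of $c$. Using (5) again, we get
$$\frac{|\langle w,c'-c\rangle|}{|c'-c|^2}\le\frac3M,\qquad\Big|\frac w{5r}\Big|_*\le\frac{57}{25M}+\frac1{5M}\le\frac3M. \tag{7}$$

Extend the affine functions $h_{c'}$ and the pencil $H$ holomorphically, and consider the tube $\mathbb R^d+10\,\mathrm iNS_i$.

By (7), each exponent in $\phi$ has imaginary part of modulus at most $8\Lambda\cdot30N/M=1<\pi/2$ on the tube. Every exponential therefore has positive real part. So $\phi$ is holomorphic near the tube and $|\phi|\le1$ on it.

For Hermitian matrices $A$ and $A'$ we have $\|e^{\mathrm i(A+\mathrm iA')}\|\le e^{\|A'\|}$. By tameness and (7), the wave factor of $g$ has modulus at most $e^{30N\Lambda/M}=e^{1/8}<2$ on the tube.

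Lemma 8 now shows that $g$ is $N$-regular. Lemma 6 estimates $\int g\,d\nu$ to within $e^{-2\Lambda}$ in time $e^{O(L)}$. By (6), this implements a $\Lambda$-oracle for $\mu$.

**Step 4: halve the radius.** For each $c\in\mathcal C$, apply Proposition 9 with $\gamma=\kappa$. Map its output back by $x\mapsto c+5rx$. All resulting points are $0.15r$-certified.

Every centroid is within $r$ of some $c\in\mathcal C$, and its weight in the corresponding $\mu$ is at least $e^{-L}/2\ge e^{-\ell}$. So it lies within $0.1r$ of an output point. Pruning the union of the lists gives a $0.45r$-cover, which is also an $(r/2)$-cover.

There are $O(kL)$ calls to Proposition 9 in total. Each takes time $e^{O(L)}$ and fails with probability at most $e^{-\ell}$. The two uses of Lemma 12 fail with total probability at most $e^{-L}/2$. For large $C_0$, the overall failure probability is at most $e^{-L}$. ∎

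## 6. Remaining proofs

**Proof of Corollary 2.** The number $\tau$ is a scale. For each $i$, with probability at least $0.99$,
$$|\langle W,\theta_j-\theta_i\rangle|\le\tau|\theta_j-\theta_i|\quad\text{for all }j.$$
By the arithmetic–geometric mean inequality, (1) holds with $\varepsilon=CL^2\tau$. This proves (a).

If $\Delta\ge CL^2\tau$, then (1) holds with $\varepsilon=e^{-L}\tau<\Delta/2$. The output then consists of exactly one point $\hat\theta_j$ within $\varepsilon$ of each $\theta_j$.

Suppose $Y=\theta_i+W$ is at least as close to $\hat\theta_j$ as to $\hat\theta_i$, where $j\ne i$. Let $u_j$ be the unit vector in the direction of $\hat\theta_j-\hat\theta_i$. Then
$$\langle W,u_j\rangle\ge\tfrac12|\hat\theta_j-\hat\theta_i|-\varepsilon\ge\Delta/2-2\varepsilon .$$
Given $Z=i$, the vectors $u_j$ are independent of the fresh noise $W$. This proves (b). ∎

**Proof of Theorem 3.** Put $\kappa=1/(40K)$. Choose $\ell=C_0L$, where $C_0\ge6$ depends on $K$ and ensures $e^{-\ell}\le e^{-L}\kappa$. Take $\Lambda$ from Proposition 9, and choose $C_K$ so that $C_KL\ge10\Lambda$.

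Project onto the subspace of Lemma 12(a), with $\eta=e^{-\ell}$. This moves each centroid by at most $e^{-\ell}R$ and makes $d\le e^\ell$. In the projected model, Lemma 12(b) gives a point $c$ within $\sigma\le R$ of the convex hull of the centroids. Hence
$$\mu=\sum_j\pi_j\delta_{x_j},\qquad x_j=\frac{\theta_j-c}{2R},$$
is supported on the unit ball.

If $f$ is a wave with a $\Lambda$-tame pencil, then $y\mapsto f((y-c)/(2R))$ is a translate of a wave of width at most $\Lambda/(2R)\le1/(20\sigma)$. So Lemmas 6 and 7 implement a $\Lambda$-oracle for $\mu$.

Apply Proposition 9, map the points back, and prune. Including the projection error, the Hausdorff error is at most
$$9\gamma\cdot2R+e^{-\ell}R\le19\gamma R.$$
Taking $\gamma=\kappa$ proves the first claim.

If $\Delta\ge R/K$, then $|x_i-x_j|\ge19\kappa$ for all $i\ne j$. We may therefore take $\gamma=e^{-L}\kappa$, which proves the second claim. In both cases the total failure probability is at most $e^{-L}$. ∎

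**Proof of Proposition 4.** Let $D$ have density $p(x)=(1-\cos x)/(\pi x^2)$. Its Fourier transform is supported on $[-1,1]$. Bernstein's inequality states that $\|f'\|_1\le\|f\|_1$ for integrable functions with this Fourier support. Hence $\|p^{(n)}\|_1\le1$.

Take the nodes $x_a=R(n+a)/(2n)$ for $0\le a<n$. Let $c_a$ be the Lagrange coefficients that satisfy $q(0)=\sum_ac_aq(x_a)$ for all polynomials $q$ of degree less than $n$. Then $\sum_ac_a=1$, and
$$|c_a|=\prod_{b\ne a}\frac{n+b}{|a-b|}\le\frac{(2n)^{n-1}}{a!\,(n-1-a)!}\le\frac{(4n)^{n-1}}{(n-1)!}\le11^n .$$

Let $U$ be the uniform measure on the nodes, and let $\beta=11^{-n}/(4n)\ge e^{-4n}$. Define
$$\nu=(1-\beta)U+\beta\delta_0,\qquad\nu'=(1-\beta)U+\beta\sum_ac_a\delta_{x_a}.$$
Both are probability measures with all weights at least $\beta$. Their supports are at Hausdorff distance $R/2$, and their moments of order less than $n$ agree.

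Expand $p(\cdot-x)$ in $x$ to degree $n-1$. For $0\le x\le R$, the remainder has $L^1$ norm at most $R^n/n!$. The polynomial terms have the same integral under $\nu$ and $\nu'$. So the total variation distance between $\nu*D$ and $\nu'*D$ is at most $R^n/n!\le(eR/n)^n$. ∎
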